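\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{quest}[theorem]{Question}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\D}{\Delta}
\newcommand{\OO}{\mathcal O}
\newcommand{\F}{\mathcal F}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Global deformations of cubic hypersurfaces]{Global deformations of cubic
hypersurfaces and of intersections of two quadrics}
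\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Deformation in the large, cubic hypersurface, Moishezon manifold,
free rational curve, second Chern character}
\subjclass[2020]{32G05, 14D15, 14J45, 14J70, 32J18}

\begin{document}

\begin{abstract}
We prove that a compact complex manifold which is deformation equivalent to a
smooth cubic hypersurface of dimension $n\ge7$ is a smooth cubic hypersurface.
The same holds for smooth complete intersections of two quadrics of dimension
$n\ge5$. The manifolds in the deformation are not assumed to be K\"ahler.
\end{abstract}

\maketitle

\section{Introduction}

We call a proper holomorphic submersion $\pi:\X\to S$ with connected fibers a
\emph{smooth family}, and we denote its fibers by $X_t$. The base $S$ is a
connected complex manifold, most often a disk $\D$ around $0\in\C$.

Kodaira and Spencer \cite{KS} showed that small deformations of a smooth
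hypersurface of dimension at least three are hypersurfaces. The corresponding
global question, which they raised for projective space, is the following.

\begin{quest}\label{q}
Suppose that one fiber of a smooth family is a hypersurface of degree $d$ in
$\PP^{n+1}$, where $n\ge3$. Is every fiber such a hypersurface?
\end{quest}

The answer is yes for $d=1$ by Siu \cite{Siu}, for $d=2$ by Hwang \cite{Hwang},
and for $d=n=3$ by Nakamura \cite{Nakamura}. For $d=3$ and K\"ahler fibers it
follows from Fujita's classification of del Pezzo manifolds \cite{Fujita}. The
difficulty is that a limit of projective manifolds need not be K\"ahler
\cite{Hir62}. Moreover, there are nonprojective Moishezon manifolds with Picard
group $\Z$ and big anticanonical bundle \cite{Kol91,Nakamura}. For families whose
general fibers are mutually isomorphic, Li \cite{Li} recently removed the K\"ahler
hypothesis when these fibers are Moishezon of nonnegative Kodaira dimension, and
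Rao--Wang \cite{RW} proved rigidity theorems for non-ruled fibers in Fujiki's class.
Cubics are uniruled and have moduli. They also have no holomorphic vector fields,
which are the main tool in degrees one and two.

We answer Question~\ref{q} for cubics in all dimensions from seven on.

\begin{theorem}\label{thm:main}
Let $\pi:\X\to S$ be a smooth family of relative dimension $n$.
\begin{enumerate}
\item If $n\ge7$ and one fiber is a cubic hypersurface, then so is every fiber.
\item If $n\ge5$ and one fiber is a complete intersection of two quadrics, then so
is every fiber.
\end{enumerate}
\end{theorem}

The bounds on $n$ come from one dimension count, in
Proposition~\ref{prop:lines}. We do not treat the smaller dimensions. The statement
is false for quartics in every dimension.

\begin{example}[Mori \cite{Mori}]
For general forms $q,f$ of degrees $2,4$ in $x_0,\dots,x_{n+1}$, the equations
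$ty=q(x)$, $y^2=f(x)$ define a smooth family in $\PP(1^{n+2},2)$ for small $t$.
The fibers over $t\ne0$ are quartics, and the fiber over $0$ is a double cover of a
quadric.
\end{example}

Theorem~\ref{thm:main} reduces to a statement about limits.

\begin{theorem}\label{thm:limit}
Let $\pi:\X\to\D$ be a smooth family. Suppose that the fibers $X_t$, $t\ne0$, are
cubic hypersurfaces of dimension $n\ge7$, respectively complete intersections of two
quadrics of dimension $n\ge5$. Then $X_0$ is a manifold of the same kind.
\end{theorem}

The embeddings of the $X_t$ converge to a meromorphic map
$\varphi:X_0\dashrightarrow\PP^N$. We show in three steps that it is an embedding.

In Section~\ref{sec:lines} we cover $X_0$ by lines with the usual normal bundle.
Taking limits of lines is not enough, since curves in $X_0$ may have negative
degree. We use instead that $\ch_2(T_{X_0})$ is a multiple of $c_1^2$. This relation
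gives a positive definite quadratic form on splitting types, which replaces the
degree in Mori's bend-and-break. The link between $\ch_2$ and surfaces swept out by
rational curves is familiar in the projective case from de~Jong--Starr \cite{dJS}.

In Section~\ref{sec:fibers} we prove that $\varphi$ is generically finite. As in
\cite{Kol91,Nakamura}, a basic fact is that all divisors of degree one on $X_0$ are
prime. Together with the lines, it shows that the fibers of $\varphi$ have dimension
at most two. They are then excluded by a variant of the theorems of Wahl \cite{Wahl}
and Araujo--Druel--Kov\'acs \cite{ADK} which needs no ampleness. Here a vector field
is extended across a set of codimension two by Hartogs' theorem and then integrated,
a device also used in \cite[Proposition~3.1]{Li}.

In Section~\ref{sec:image} we remove the base locus of $\varphi$ by a discrepancy
computation and a purity lemma.

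\subsection*{Notation and conventions}
In Sections~\ref{sec:prelim}--\ref{sec:image}, $\pi$ is as in
Theorem~\ref{thm:limit} and $M=X_0$. We shrink $\D$ without comment. We put
\[
(\delta,N,a)=(3,n+1,6)\quad\text{or}\quad(4,n+2,4)
\]
for cubics and for intersections of two quadrics, respectively. A rational curve is
a nonconstant map $f:\PP^1\to M$. Its \emph{splitting type} is the vector
$g=(g_1\ge\dots\ge g_n)$ with $f^*T_M\simeq\bigoplus\OO(g_i)$. Always $g_1\ge2$, and
$f$ is \emph{free} if $g_n\ge0$.

\section{Moishezon and extension preliminaries}\label{sec:prelim}

\subsection{The limit linear system}

We have $H^2(\X,\Z)\simeq H^2(X_t,\Z)\simeq\Z$, and $c_1(K_{\X/\D})$ is divisible by
$n-1$. By the Kummer sequence there is a line bundle $L$ on $\X$ with
$-K_{\X/\D}=(n-1)L$. It restricts to $\OO(1)$ on $X_t$ for $t\ne0$. By Ehresmann's
theorem, the following relations hold on $M$:
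\begin{equation}\label{eq:chern}
L^n=\delta,\qquad c_1(T_M)=(n-1)L,\qquad 2\ch_2(T_M)=(n-1-a)L^2 .
\end{equation}

The sheaf $\pi_*L$ is free of rank $N+1$. A basis $s_0,\dots,s_N$ restricts to
linearly independent sections on $M$. Let $V\subset H^0(M,L)$ be their span, $B$ its
base locus, $\varphi:M\dashrightarrow\PP^N$ the associated map, and $Z$ the closure
of its image.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item $L|_M$ is big, $M$ is Moishezon, $\operatorname{Pic}(M)=\Z L$, and $M$ has no
nonzero holomorphic $1$-forms or $2$-forms.
\item Every nonzero effective divisor on $M$ lies in $|jL|$ for some $j\ge1$. Every
member of $|L|$ is a prime divisor.
\item $B$ has codimension at least two, and $Z$ lies on no quadric of rank $\le4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Bigness follows from semicontinuity. So $M$ is Moishezon and has a Hodge
decomposition, and (1) follows from $b_1=0$ and $H^2(M,\Z)=\Z c_1(L)$. Part (2)
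follows from (1). By (2), independent sections of $L$ have distinct prime divisors.
This bounds $B$, and it excludes the relations $x_0x_1=x_2x_3$, $x_0x_1=x_2^2$,
$x_0x_1=0$ and $x_0^2=0$ among independent sections.
\end{proof}

The kernel of $\operatorname{Sym}^j\pi_*L\to\pi_*L^j$ is a subbundle. So the
equations of $X_t$ extend to a nonzero cubic, respectively a pencil of quadrics, at
$t=0$. They define a subspace $\Y\subset\PP^N\times\D$ with $Z\subset Y_0$. By
Lemma~\ref{lem:basic}(3), $Y_0$ is a complete intersection of dimension $n$. The
$s_i$ define a bimeromorphic map $\X\dashrightarrow\Y$, which is an isomorphism over
$t\ne0$.

By Hironaka's Chow lemma \cite{Hir75}, some modification of $\X$ is projective over
$\D$, and it is an isomorphism over a general point of $M$. Hence there are
meromorphic functions $\phi_1,\dots,\phi_n$ on $\X$ such that
\begin{equation}\label{eq:coordinates}
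(\phi_1,\dots,\phi_n,t)\text{ are local coordinates at a general point of }M .
\end{equation}
Being meromorphic on $\Y$, they are rational functions of the $s_i/s_0$ with
coefficients meromorphic in $t$.

\subsection{Free curves}

The manifold $M$ is a proper algebraic space \cite{Artin}, and the deformation theory
of \cite[II.3]{Kol96} applies to it unchanged. Free curves are unobstructed, they
deform to the nearby fibers $X_t$, and their evaluation maps are smooth. A general
deformation of a free curve avoids any given subset of codimension two. Every
rational curve through a very general point is free. Since $-K_M$ is big, the
canonical class of a projective model of $M$ is not pseudoeffective. So $M$ is
uniruled \cite{BDPP} and free curves exist. As $L$ is big, it has positive degree on
every curve through a general point. A \emph{line} is a rational curve of $L$-degree
one. It is \emph{standard} if its splitting type is $(2,1,\dots,1,0,0)$.

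\subsection{Two extension lemmas}

\begin{lemma}\label{lem:hartogs}
Let $F(z,y,t)$ be a holomorphic map to a complex manifold, defined on the part
$t\ne0$ of a polydisk around $0\in\C^3$. Suppose that $F(z,0,t)$ extends
holomorphically across $t=0$, and that $F$ extends holomorphically near $(z,0,0)$ for
every $z\ne0$. Then $F$ extends holomorphically near the origin.
\end{lemma}

\begin{proof}
Choose a chart $U$ and a small closed disk $D$ around $0$ with
$F(D\times0\times0)\subset U$. For small $\varepsilon$, the map $F$ is holomorphic
with values in $U$ near $\partial D\times\{|y|,|t|<\varepsilon\}$. Expand its
components in Laurent series in $z$. If $t\ne0$ is small and $y$ is small in terms of
$t$, then $F(D\times y\times t)\subset U$, and the negative Laurent coefficients
vanish at $(y,t)$. So they vanish identically, and the series gives the extension.
\end{proof}

\begin{lemma}\label{lem:purity}
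Let $W\to\D$ be a holomorphic submersion of relative dimension $d$. Let
$\psi:W\to\C^{d+c}\times\D$ be a holomorphic map over $\D$ with image in
$\{F_1=\dots=F_c=0\}$. Suppose that, outside an analytic subset of codimension at
least three in $W$, the map $\psi$ is an immersion and the relative differentials of
$F_1,\dots,F_c$ are independent at $\psi(w)$. Then both properties hold on all of
$W$.
\end{lemma}

\begin{proof}
The complex $0\to\OO_W^c\to\OO_W^{d+c}\to\Omega_{W/\D}\to0$ given by $dF$ and
$d\psi$ is exact outside codimension three. By the Buchsbaum--Eisenbud criterion
\cite[Theorem~20.9]{Eis}, it is a locally free resolution of its cokernel. A nonzero
module of projective dimension at most two has support of codimension at most two. So
the cokernel vanishes, and the complex is exact on every fiber.
\end{proof}

\section{Constructing standard lines}\label{sec:lines}

\subsection{A quadratic form on splitting types}

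Let $\Lambda\subset\Z^n$ be the lattice of vectors whose coordinate sum is divisible
by $n-1$. For $u,v\in\Lambda$ put
\[
d(u)=\frac1{n-1}\sum u_i,\qquad
\ip uv=\sum u_iv_i-(n-1-a)\,d(u)\,d(v),\qquad \|u\|^2=\ip uu .
\]
This form is positive definite, by Cauchy--Schwarz and $n(n-1-a)<(n-1)^2$. The
splitting type $g$ of a rational curve lies in $\Lambda$, and $d(g)$ is its
$L$-degree.

\begin{lemma}\label{lem:lattice}
Let $b\ge2$ be an integer, and let $g\in\Lambda$ satisfy $d(g)=1$ and
$0\le g_i\le b$. Then $2\ip gu\le b\|u\|^2$ for all $u\in\Lambda$. Call $u$
\emph{extremal} if equality holds. For extremal $u$ we have:
\begin{enumerate}
\item $d(u)=0$, or else $d(u)=1$ and $b=2$;
\item if $d(u)=0$, then all entries of $u-u'$ are $\le1$ for every extremal $u'$,
including $u'=0$;
\item if $d(u)=1$, then all entries of $g-u$ are $\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $l=d(u)$ and $v_i=u_i-l$. Expanding, we find
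\[
\|u\|^2-\frac2b\ip gu
=\sum_i v_i\Bigl(v_i+1-\frac{2g_i}b\Bigr)+l\Bigl((a-1)l+1-\frac{2a}b\Bigr).
\]
Since $v_i$ and $l$ are integers, every term on the right is nonnegative. The last
term vanishes only in the cases listed in (1). The $i$-th term vanishes only if
$v_i=0$, or $v_i=1$ and $g_i=b$, or $v_i=-1$ and $g_i=0$. This gives (2) and (3).
\end{proof}

Let $\Sigma$ be a smooth projective surface, fibered over a curve with general fiber
$\Phi\simeq\PP^1$. Let $f:\Sigma\to M$ be a morphism which is nonconstant on $\Phi$,
with splitting type $h$ there. Split $f^*T_M$ on the generic fiber, and extend the
partial sums $\OO(h_1)\oplus\dots\oplus\OO(h_i)$ to saturated subsheaves
$\mathcal V_i\subset f^*T_M$. Then
$\mathcal V_i/\mathcal V_{i-1}\simeq\mathcal I_i\otimes A_i$, where $A_i$ is a line
bundle and $\mathcal I_i$ is an ideal of finite colength. Let $\lambda\ge0$ be the
sum of these colengths. Put $A=(A_1,\dots,A_n)$ and
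\[
\|A\|^2=\sum A_i^2-(n-1-a)(f^*L)^2 .
\]
Since $\sum A_i=(n-1)f^*L$, each divisor $D$ gives a vector $A\cdot D\in\Lambda$ with
$d(A\cdot D)=f^*L\cdot D$. If $A\equiv\sum u_\alpha D_\alpha$ with
$u_\alpha\in\Lambda$, then
$\|A\|^2=\sum\ip{u_\alpha}{u_\beta}D_\alpha\cdot D_\beta$.

\begin{lemma}\label{lem:surface}
\begin{enumerate}
\item $\|A\|^2=2\lambda\ge0$.
\item Let $C$ be a section. If $f$ contracts $C$, then $\ip h{A\cdot C}\le0$. If
$f|_C$ is a rational curve of splitting type $g$, then $\ip h{A\cdot C}\le\ip hg$.
\item Suppose $\lambda=0$. If $D\simeq\PP^1$ and all entries of $A\cdot D$ are
$\le1$, then $f$ contracts $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is \eqref{eq:chern} combined with
$\ch_2(f^*T_M)=\frac12\sum A_i^2-\lambda$. For (2), put $g=0$ if $C$ is contracted.
The map $\mathcal V_i|_C\to f^*T_M|_C$ is generically injective, so
\begin{equation}\label{eq:partial}
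(A_1+\dots+A_i)\cdot C\le g_1+\dots+g_i ,
\end{equation}
with equality for $i=n$. Since $h$ is decreasing, summation by parts gives (2). In
(3), the bundle $f^*T_M|_D$ is an iterated extension of line bundles of degree
$\le1$, so it receives no nonzero map from $T_D$.
\end{proof}

\subsection{Existence of lines}

\begin{proposition}\label{prop:lines}
$M$ contains a free line.
\end{proposition}

\begin{proof}
Choose a free curve $f_0$ whose splitting type $g$ has minimal norm. The norm does
not increase under general deformation, so we may assume that $f_0$ passes through a
very general point. We may also assume $d=d(g)\ge2$. Extend $f_0$ to a family
$f_t:\PP^1\to X_t$. We regard it as a curve $f$ on the generic fiber $X_\K$, where
$\K$ is the algebraically closed field of convergent Puiseux series in $t$. Finite
base changes do not affect $M$, and we make them as needed.

\emph{Step 1: a surface ruled by lines.}
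The space $H^0(f^*T_{X_\K}(-2))$ has dimension at least $(n-1)d-n$. We seek a nonzero
element $v$ such that the line through $f(z)$ in the direction $v(z)$ lies in $X_\K$
for general $z$.

For two quadrics, the condition is that the second fundamental form
$\mathrm{II}(v,v)\in H^0(\OO(2d-4))^{\oplus2}$ vanishes. This gives $4d-6$
homogeneous equations. For a cubic, $\mathrm{II}(v,v)$ lies in $H^0(\OO(3d-4))$. When
it vanishes, the value of the cubic on a local lift of $v$ to $\K^{N+1}$ does not
depend on the lift, and defines an element of $H^0(\OO(3d-6))$. This must vanish too,
so we have $6d-8$ homogeneous equations in all. The number of unknowns exceeds the
number of equations by at least
\[
(n-5)(d-1)+1,\quad\text{respectively}\quad(n-7)(d-1)+1 .
\]
Hence $v$ exists. It spans a subbundle $\OO(m)\subset f^*T_{X_\K}$ with $m\ge2$. The
Euler sequence gives an extension $0\to\OO\to\mathcal W\to\OO(m)\to0$ inside
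$\OO(d)^{N+1}$. Let $R$ be the bundle of lines in $\mathcal W$, and $C$ the section
defined by $\OO$. Then $C^2=m$, and there is a morphism $F:R\to X_\K$ which restricts
to $f$ on $C$ and maps the rulings isomorphically to lines.

\emph{Step 2: a limit of the surface.}
Split $\mathcal W$ over the two standard charts of $\PP^1$, so that the transition
cocycle $\beta$ is a combination of the monomial basis of $H^1(\OO(-m))$. On each
chart we get a fiber coordinate $y$ with $C=\{y=0\}$. Substituting $t^\nu y$ for $y$
multiplies $\beta$ by $t^\nu$. Put $\nu_1=-\ord_t\beta$, which is $-\infty$ if
$\beta=0$. Each rational $\nu\ge\nu_1$ thus gives a smooth family $\mathcal R\to\D$
of ruled surfaces and a meromorphic map $F:\mathcal R\dashrightarrow\X$, holomorphic
for $t\ne0$. Let $C_0\subset R_0$ be the limit of $C$. If $\nu>\nu_1$, then
$R_0=\mathbb F_m$, and the negative section $C_\infty=\{y=\infty\}$ is the only curve
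disjoint from $C_0$. If $\nu=\nu_1$, the limit extension is nonsplit and $C_0$ is
ample.

With the functions of \eqref{eq:coordinates}, write $\phi_i\circ F=P_i(y)/P_0(y)$ in
the original coordinate. Here $P_0,\dots,P_n\in\K(z)[y]$ have no common factor and
$P_0(0)=1$. They are not all constant in $y$. Let $\nu_0$ be the least rational number
such that no coefficient of any $P_i(t^{\nu_0}y)$ has a pole along $t=0$. Take
$\nu=\max(\nu_0,\nu_1)$ and use the rescaled coordinate from now on. By
\eqref{eq:coordinates}, $F$ is holomorphic at all but finitely many points of $C_0$.
By Lemma~\ref{lem:hartogs}, it is holomorphic near $C_0$. Let
$F_0:R_0\dashrightarrow M$ be its restriction.

Suppose $\nu=\nu_1$. Since $C_0$ is ample, the indeterminacy locus of $F$ is finite.
A very general ruling of $R_0$ avoids it, and so has $L$-degree one. It passes through
a very general point of $M$, and is the required free line.

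\emph{Step 3: the case $\nu=\nu_0>\nu_1$ is impossible.}
First, $F_0$ is nonconstant on a general ruling. Otherwise the reductions $\bar P_i$
modulo $t$ are multiples of $\bar P_0$ by functions of $z$. By the choice of $\nu_0$,
the polynomial $\bar P_0$ is then nonconstant in $y$, so it vanishes on a multisection
other than $C_\infty$. This multisection meets $C_0$. At its general point, $F$ is
therefore holomorphic, with value $f_0(z)$ for general $z$. All $P_i/P_0$ are then
holomorphic near that point, although $P_0$ vanishes on a divisor other than
$\{t=0\}$. This contradicts coprimality.

A very general ruling is thus a free curve, and its splitting type $h$ satisfies
$\|h\|\ge\|g\|$. Resolve $F_0$ by a minimal sequence of blow-ups $\Sigma\to R_0$.
Their centers lie away from $C_0$. Let $E_\alpha$ be the total transforms of the
exceptional curves, and write
$A\equiv hC_\infty+c\,\Phi-\sum u_\alpha E_\alpha$, where $c=A\cdot C_0$ and
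$C_\infty$ is pulled back from $R_0$. By Lemma~\ref{lem:surface},
\[
2\lambda+\s```

```latex
um\|u_\alpha\|^2+m\|h\|^2=2\ip hc\le2\ip hg\le\|h\|^2+\|g\|^2\le2\|h\|^2 .
\]
Hence $m=2$, $h=g$, $\lambda=0$, and all $u_\alpha$ vanish. By
Lemma~\ref{lem:surface}(3) and minimality, $\Sigma=R_0$. Moreover, \eqref{eq:partial}
is an equality whenever $g_i>g_{i+1}$. So the corresponding subbundles $\mathcal V_i$
restrict to the Harder--Narasimhan filtration on $C_0$. Each of their successive
quotients restricts to a sum of copies of one $\OO(j)$, $j\ge0$, both on $C_0$ and on
every ruling. It is therefore a sum of copies of $\OO(jC_\infty+j\Phi)$, which has
degree $-j$ on $C_\infty$. Thus $F_0^*T_M|_{C_\infty}$ has no positive summand, and
$F_0$ contracts $C_\infty$. But $F_0^*L\cdot C_\infty=-d\ne0$, a contradiction.
\end{proof}

\subsection{The splitting type of a general line}

\begin{proposition}\label{prop:standard}
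A general deformation of a free line is standard.
\end{proposition}

\begin{proof}
Let $g$ be its splitting type, and put $b=g_1$. If $g$ is not standard, then $b\ge3$
or $g_1=g_2=2$. By generic smoothness, the deformations of a general such map which
fix the images of $b$ given points of $\PP^1$ form a family of dimension
$\#\{i:g_i=b\}$.

Suppose $b\ge3$. A curve in this family gives a rational map
$\PP^1\times W\dashrightarrow M$, with $W$ a smooth projective curve. Resolve it by a
minimal sequence of blow-ups. Let $C$ be the class of $\{\mathrm{pt}\}\times W$, and
write $A\equiv gC+c\,\Phi-\sum u_\alpha E_\alpha$. There are $b$ contracted sections
$C_j\equiv C-\sum_{\alpha\in J_j}E_\alpha$, where the $J_j$ are disjoint. Put
$J=\bigcup J_j$. Summing Lemma~\ref{lem:surface}(2) over $j$ gives
$b\ip gc\le\sum_J\ip g{u_\alpha}$. As $\|A\|^2=2\ip gc-\sum\|u_\alpha\|^2$, we obtain
\begin{equation}\label{eq:budget}
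2\lambda+\sum_{\alpha\notin J}\|u_\alpha\|^2
\le\sum_{\alpha\in J}\Bigl(\frac2b\ip g{u_\alpha}-\|u_\alpha\|^2\Bigr).
\end{equation}
By Lemma~\ref{lem:lattice}, $\lambda=0$ and every $u_\alpha$ is extremal, with entries
$\le1$. The last exceptional curve would thus be contracted, so there are no
blow-ups. By the rigidity lemma the family of maps is constant, a contradiction.

Suppose $g_1=g_2=2$. Choose a one-parameter family of lines with varying image
through two distinct fixed points. It gives a generically finite morphism
$f:\Sigma\to M$ with two disjoint contracted sections $C_1,C_2$. In particular
$e=-C_1^2>0$. We may assume that $f$ contracts no $(-1)$-curve in a fiber. Contract
each fiber onto the component which meets $C_1$. With respect to the resulting ruled
surface,
\[
C_2\equiv C_1+e\Phi-\sum_{\alpha\in J}E_\alpha,\qquad
A\equiv g(C_1+e\Phi)+c\,\Phi-\sum u_\alpha E_\alpha ,
\]
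where $J$ indexes the blow-ups centered on $C_2$. We compute
\[
\|A\|^2=\ip g{A\cdot C_1}+\ip g{A\cdot C_2}
+\sum_{\alpha\in J}\ip g{u_\alpha}-\sum\|u_\alpha\|^2 ,
\]
so \eqref{eq:budget} holds with $b=2$. Thus $\lambda=0$, every $u_\alpha$ is extremal,
and $u_\alpha=0$ for $\alpha\notin J$. A blow-up away from $C_2$ would lead to a
$(-1)$-curve with $u_\alpha=0$, which $f$ would contract. Hence any singular fiber is
a chain
\[
\Phi-E_1,\ E_1-E_2,\ \dots,\ E_{s-1}-E_s,\ E_s
\]
whose two ends are not contracted. Apply Lemmas~\ref{lem:lattice}
and~\ref{lem:surface}(3) along it. The first curve gives $d(u_1)=0$. If $d(u_i)=0$,
then $E_i-E_{i+1}$ is contracted, so $d(u_{i+1})=0$. Thus $d(u_s)=0$ and $E_s$ is
contracted, which is absurd. So there are no singular fibers, and
$e=f^*L\cdot(C_2-C_1)=0$, a contradiction.
\end{proof}

\section{Removing the fibers of the limit map}\label{sec:fibers}

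Put $k=n-\dim Z$. Let $\F\subset T_M$ be the saturated subsheaf of rank $k$ tangent
to the fibers of $\varphi$.

\subsection{A bound on the fiber dimension}

\begin{proposition}\label{prop:bound}
If $k>0$, then $k\le2$ and $\det\F\simeq L^k$.
\end{proposition}

\begin{proof}
The bundle $\mathcal J$ of first jets of $L$ is an extension of $L$ by
$\Omega_M\otimes L$. Let $\mathcal N$ be the kernel of $V\otimes\OO_M\to\mathcal J$.
It has rank $N-\dim Z\ge k+1$. Let $\mathcal A$ be the saturation of the image, and
write $\det\mathcal A=L^\gamma$. Then $\gamma\ge1$. Indeed, otherwise the Pl\"ucker
coordinates of $\mathcal N$ would be constant, and a nonzero section would have zero
jet everywhere. Away from $B$, the sheaf $\mathcal A$ is an extension of $L$ by
$(T_M/\F)^*\otimes L$. Hence
\begin{equation}\label{eq:detF}
\det\F\simeq L^{k-2+\gamma}.
\end{equation}

Fix an irreducible component of the space of free lines, and let $\ell$ be a general
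member. It is standard, hence immersed. It avoids $B$, and the above sheaves are
subbundles along it. The bundle $\mathcal J|_\ell$ is an extension of
$J^1(\OO_{\PP^1}(1))=\OO^2$ by $N_\ell^*(1)$, so it equals
$\OO(1)^2\oplus\OO^{n-1}$. The summand $\OO(1)^2$ is the annihilator of the positive
part $T^+(\ell)\subset T_M|_\ell$, twisted by $L$. As $\mathcal A|_\ell$ is
generically generated, it is a sum of $\OO(1)^\gamma$ and a trivial bundle. Thus
$\gamma\le2$, and $\mathcal S(\ell)=T^+(\ell)+\F|_\ell$ is a subbundle with
\[
T_M|_\ell/\mathcal S(\ell)\simeq\OO^\gamma .
\]

Through a general point $x\in\ell$ there is another such line $\ell'$ with
$T_x\ell\not\subset\mathcal S_x(\ell')$. Suppose not. Then each $\mathcal S_x(\ell')$
contains the cone of tangent vectors of all general lines through $x$, and hence its
tangent spaces $T_x^+(\ell)$. So $\mathcal S_x(\ell)$ is independent of $\ell$. It
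defines a distribution of corank $\gamma$ whose normal sheaf has degree zero on
$\ell$, and therefore trivial determinant. This gives a nonzero holomorphic
$\gamma$-form, contrary to Lemma~\ref{lem:basic}.

Let $\Theta$ be the locus swept out by the small deformations of $\ell'$ which still
meet $\ell$ near $x$. As $\ell'$ is free, these deformations form a smooth family.
Its tangent space consists of the sections of $T_M|_{\ell'}$ whose value at $x$ lies
in $T_x\ell$. At a general point of $\ell'$, these sections span $T^+(\ell')$ together
with a vector outside $\mathcal S(\ell')$. So $\dim\Theta\ge n-1$, and if $\gamma=1$,
then $\varphi(\Theta)$ is Zariski dense in $Z$.

Let $V_\ell\subset V$ be the space of sections whose first jet vanishes along $\ell$.
They vanish on every line meeting $\ell$, and so on $\Theta$. If $\gamma=1$, this
forces $V_\ell=0$. If $\gamma=2$, it forces $\dim V_\ell\le1$, because members of
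$|L|$ are prime. On the other hand, $\mathcal N|_\ell$ is a subbundle of
$V\otimes\OO$ of degree at least $-\gamma$. It has at least $k+1-\gamma$ trivial
summands, and these are spanned by elements of $V_\ell$. Therefore
$k+1-\gamma\le\gamma-1$. If $k>0$, we get $\gamma=2$ and $k\le2$, and
\eqref{eq:detF} completes the proof.
\end{proof}

\subsection{Linearizing at the base locus}

\begin{proposition}\label{prop:finite}
The map $\varphi$ is generically finite.
\end{proposition}

\begin{proof}
Otherwise $k\in\{1,2\}$, and $\F$ is defined by a section
$\zeta\in H^0(M,\bigwedge^kT_M\otimes L^{-k})$. We will construct a nonzero effective
divisor disjoint from some line. This contradicts Lemma~\ref{lem:basic}(2).

\emph{Step 1: the leaves.}
Let $\nu:P\to M$ be the normalization of the closure of a general leaf. As $\varphi$
is constant on the leaf, $\nu^{-1}(B)$ is the support of a divisor in $|\nu^*L|$. The
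field $\zeta$ induces a rational section $\zeta_P$ of $-K_P-k\nu^*L$. We claim that
its divisor $D_P$ is effective and contains $\nu^{-1}(B)$; compare \cite{ADK}.

Trivialize $L$ locally. Put $\xi=\zeta$ if $k=1$. If $k=2$, put $\xi=\iota_{du}\zeta$,
where $u$ is a local holomorphic function on $M$. The flow of the vector field $\xi$
preserves $\varphi$, hence its indeterminacy locus $B$, and it lifts to $P$. At a
general point $p$ of a prime divisor of $P$, we can choose $u$ to be a coordinate on
that divisor, since $\nu$ is finite. The lift of $\xi$ is holomorphic, so $\zeta_P$
is holomorphic at $p$. If $\zeta_P(p)\ne0$, the lift is transverse to the divisor,
which therefore does not lie in $\nu^{-1}(B)$. This proves the claim. In the last case
we also have $\zeta(\nu(p))\ne0$, since a flow fixing $\nu(p)$ would fix $p$.

If $k=1$, it follows that $P=\PP^1$ and $\deg\nu^*L=\deg D_P=1$. If $k=2$, let
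$\widetilde P$ be the minimal resolution of $P$, a projective surface. Its canonical
class is nef over $P$. By the negativity lemma \cite[Lemma~3.39]{KM}, the divisor
$\widetilde D$ of $\zeta_P$ on $\widetilde P$ is effective and contains the whole
preimage of $B$. So $-K_{\widetilde P}$ is big. A general fiber $C$ of a ruling of
$\widetilde P$ would have $L\cdot C\ge1$, hence would meet the preimage of $B$, and
$2=2L\cdot C+\widetilde D\cdot C\ge3$. Thus $\widetilde P=\PP^2$. In both cases we
conclude that $P=\PP^k$, that $\nu^*L=\OO(1)$, and that $D_P=\nu^{-1}(B)$ is a reduced
hyperplane.

These spaces form a $\PP^k$-bundle $\mathcal P\to T$ over a smooth variety, with a
relative hyperplane $\mathcal D$ and a birational morphism $f:\mathcal P\to M$. Let
$C$ be a general line in a general fiber, and put $p=C\cap\mathcal D$ and $x=f(p)$. By
the above, $\F$ is regular along $f(C\setminus p)$. The ramification divisor of $f$
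has degree $(n-1)-(k+1)$ on $C$. So its multiplicity along $\mathcal D$ is at most
$n-k-2$.

\emph{Step 2: a local retraction.}
Choose $\xi$ near $x$ as in Step~1. Near $p$, take coordinates $(w,v)$ on
$\mathcal P$, where $\mathcal D=\{w=0\}$ and $v$ consists of coordinates on $T$,
together with $u\circ f$ if $k=2$. Then $\xi$ lifts to $\alpha\,w\partial_w$ for a
unit $\alpha$. Some positive integer multiple of $\alpha(0,v)$ is an eigenvalue of the
linear part of $\xi$ at its zero $f(0,v)$, as one sees from the first nonconstant
Taylor term of $w\mapsto f(w,v)$. So $\alpha(0,v)$ is locally constant on the fibers
of $f|_{\mathcal D}$. This map has constant rank near $p$. After dividing $\xi$ by a
unit on $M$ and changing $w$, we may therefore assume that $\xi$ lifts to
$w\partial_w$.

The flow of $\xi$ at time $2\pi i$ is defined near $x$. It is the identity on the
image of a neighborhood of $p$, which has nonempty interior. So it is the identity,
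and $\xi$ generates a local circle action. By averaging, we find coordinates at $x$
with $\xi=\sum a_iz_i\partial_{z_i}$ and $a_i\in\Z$. Then
$z_i\circ f=w^{a_i}b_i(v)$ with $b_i\ne0$, so $a_i\ge0$. The Jacobian of $f$ vanishes
to order $\sum a_i-1$ along $\mathcal D$, whence $\sum a_i\le n-k-1$. The zero
manifold $M^\xi$ of $\xi$ thus has dimension at least $k+1$. The coordinate projection
$\rho$ onto $M^\xi$ satisfies
\begin{equation}\label{eq:retraction}
\rho(f(w,v))=f(0,v).
\end{equation}
In particular, $f|_{\mathcal D}$ is a submersion onto $M^\xi$ near $p$.

\emph{Step 3: a first integral.}
The subvarieties $f(\mathcal D_\tau)$, $\tau\in T$, have dimension $k-1$, so they vary
with $\tau$. Choose a nonconstant rational function $\chi$ on $T$ which depends only
on $f(\mathcal D_\tau)$. As $p$ is general, $\chi$ is regular at $p$. We claim that,
near $p$, it is constant on the fibers of $f|_{\mathcal D}$. This is clear for $k=1$.

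Let $k=2$. In a local trivialization of $L$, the vector field
$\theta=\iota_{ds/s}\zeta$ does not depend on $s\in V\setminus0$, because ratios of
such sections are constant along $\F$. It is therefore holomorphic outside $B$, and it
extends across $B$ by Hartogs' theorem. On each leaf, $\zeta_P$ and a general $s$
vanish simply along $D_P$. So the lift of $\theta$ is nonzero and tangent to $D_P$
along that line. Consequently, for $p'\in\mathcal D_\tau$ near $p$, the curve
$f(\mathcal D_\tau)$ is the Zariski closure of the integral curve of $\theta$ through
$f(p')$. It is determined by $f(p')$, which proves the claim.

Now regard $\chi$ as a meromorphic function on $M$. By the claim and
\eqref{eq:retraction}, it is holomorphic near $x$. Its polar divisor is nonzero, is
invariant under $\F$, and does not contain $f(C)$. So it also misses
$f(C\setminus p)$, along which $\F$ is regular. This divisor is disjoint from the line
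$f(C)$, as required.
\end{proof}

\section{Identifying the image}\label{sec:image}

By Proposition~\ref{prop:finite}, $Z$ is an irreducible component of $Y_0$.

\begin{lemma}\label{lem:cases}
One of the following holds.
\begin{enumerate}
\item[(A)] $Y_0=Z$ is normal with canonical singularities.
\item[(B)] $\delta=3$ and $Y_0=\{q_0l_0=0\}$, where $Z=\{q_0=0\}$ is a quadric of rank
$\ge5$ and $l_0$ is a linear form.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\delta=4$, each singular point of $Y_0$ lies in the vertex of a quadric of the
pencil. These quadrics have rank $\ge5$, so the singular locus has dimension at most
$n-2$. Thus $Y_0$ is normal, and hence irreducible. If $\delta=3$ and (B) fails, then
$Y_0=Z$ is an integral cubic. If it were not normal, it would be singular along a
linear space $\{x_0=x_1=0\}$, with equation $x_0^2m_0+x_0x_1m_1+x_1^2m_2$. The prime
divisor of $x_0$ on $M$ would then lie in that of $m_2$. So $m_2$ would be a multiple
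of $x_0$, and the cubic would be reducible.

It remains to show that a normal $Y_0$ has rational, or equivalently canonical,
singularities. A general linear surface section through a point $y\in Y_0$ is a normal
Gorenstein del Pezzo surface. Such a surface has rational double points or is a cone
over an elliptic curve \cite{HW}. A singularity with a rational hyperplane section is
rational \cite{Elkik}. So $Y_0$ has a rational singularity at $y$ unless it has
multiplicity $\delta$ there, that is, unless it is a cone with vertex $y$. Write $Y_0$
as an iterated cone over a variety $Y'$ which is not a cone. If $\dim Y'\ge2$, then
$Y'$ is a Fano complete intersection with rational singularities, and the cones over it
have rational singularities \cite[Section~3.1]{Kol13}. Otherwise $Y'$ is an elliptic
curve dominated by $M$, contrary to Lemma~\ref{lem:basic}(1).
\end{proof}

Put $\Pi=0$ in case (A), and $\Pi=Z\cap\{l_0=0\}$ in case (B). In case (B), $\Pi$ is a
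quadric of rank $\ge3$, so it is normal with canonical singularities. Then $(Z,\Pi)$ is
purely log terminal by inversion of adjunction \cite[Theorem~5.50]{KM}.

Let $\widetilde\X$ be the complement of the zero section in $L^{-1}$. The $s_i$ map it
to the affine cone over $\Y$. Let $\omega$ be the pullback of the relative Poincar\'e
residue form of this cone. It is holomorphic and nowhere zero for $t\ne0$. It is also
holomorphic and nonzero at a general point over $t=0$, since $\varphi$ is generically
finite and $Y_0$ is reduced along $Z$. By Hartogs' theorem,
\begin{equation}\label{eq:volume}
\omega\text{ is a nowhere vanishing relative volume form on }\widetilde\X .
\end{equation}

Choose a modification $p:\Gamma\to M$, with $\Gamma$ smooth and projective, on which
$\varphi$ becomes a morphism $\psi:\Gamma\to Z$. Write $p^*L=\psi^*\OO(1)+D$, where $D$
is the fixed divisor. Let $R=K_\Gamma-\psi^*K_Z$ be the ramification divisor. The
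residue form restricts to a generator of $\omega_Z(\Pi)\otimes\OO(n-1)$, so
\eqref{eq:volume} gives the equality of divisors
\begin{equation}\label{eq:crepant}
R-\psi^*\Pi=K_{\Gamma/M}-(n-1)D .
\end{equation}
For a prime divisor $E\subset\Gamma$, the valuation $\ord_E$ restricts on $\C(Z)$ to a
positive integer multiple of a divisorial valuation. The number
$1+\ord_E(R-\psi^*\Pi)$ is the same multiple of the log discrepancy of that valuation
for $(Z,\Pi)$; see the proof of \cite[Proposition~5.20]{KM}. The same holds with $\Pi$
omitted.

Let $B_0$ be a component of $B$ of codimension $b$. We may assume that the exceptional
divisor $E$ of its blow-up appears on $\Gamma$. Then $\mu=\ord_ED\ge1$, and
\eqref{eq:crepant} gives
\begin{equation}\label{eq:codim}
b\ge(n-1)\mu,\quad\text{with equality only if we are in case (B) and }\psi(E)=\Pi .
\end{equation}

We will also use the degree formula for a linear system $V'\supset V$ in $H^0(M,L)$
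with finite base locus. If $\varphi'$ is its map and $Z'$ its image, then
\begin{equation}\label{eq:degree}
\delta=L^n=\deg\varphi'\cdot\deg Z'+\sum_x e_x ,
\end{equation}
where $e_x>0$ is the multiplicity of the base ideal at the base point $x$.

\begin{proposition}\label{prop:A}
In case \textup{(A)}, $\varphi$ is an isomorphism from $M$ onto $Y_0$.
\end{proposition}

\begin{proof}
By \eqref{eq:codim}, $B$ is finite. By \eqref{eq:degree}, $B$ is empty and $\varphi$ is
birational. No divisor of $M$ is contracted, since a divisor in $|jL|$ has degree
$j\delta>0$. As $Y_0$ is normal, $\varphi$ is a local isomorphism onto the smooth locus
of $Y_0$ outside a subset of codimension two in $M$. This subset has codimension three
in $\X$. By Lemma~\ref{lem:purity}, applied to $\widetilde\X$, the variety $Y_0$ is
smooth and $\varphi$ is \'etale. Being birational, $\varphi$ is an isomorphism.
\end{proof}

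\begin{proposition}\label{prop:B}
Case \textup{(B)} does not occur.
\end{proposition}

\begin{proof}
We can write the equation of $\Y$ as
\[
ql+t^jc,\qquad j\ge1,\qquad c_0\notin(q_0,l_0).
\]
Here $q,l,c$ are forms of degrees $2,1,3$ with holomorphic coefficients, and the
subscript denotes the value at $t=0$. Indeed, if $c_0\in(q_0,l_0)$, we can modify $q$
and $l$ so as to increase $j$. This process stops, because the equation does not factor
over $\C[[t]]$. Since $l_0(s)\ne0$ on $M$, the section $y=q(s)/t^j$ of $L^2$ is
holomorphic on $\X$. Thus $(s,y)$ maps $\widetilde\X$ to the subspace of
$\C^{n+3}\times\D$ given by
\begin{equation}\label{eq:ci}
q(x)-t^jy=0,\qquad l(x)y+c(x)=0 .
\end{equation}

Let $G\subset M$ be the prime divisor of $l_0(s)$, and let
$G'\subset\Pi\cap\{c_0=0\}$ be the closure of its image. By \eqref{eq:crepant}, $R$ has
coefficient $1$ along $G$ and $0$ along every other prime divisor of $M$. The log
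discrepancy of a valuation on $Z$ is at least the codimension of its center if that
center meets the smooth locus. Otherwise it is at least
$\operatorname{rank}q_0-2\ge3$. So $G'$ is a prime divisor of $\Pi$, and no other
divisor of $M$ is contracted by $\varphi$. The only sections of $L$ vanishing on $G$
are the multiples of $l_0(s)$. Hence $G'$ spans the hyperplane $\{l_0=0\}$, and
$\deg G'\ge3$.

Suppose $\deg G'=3$. Then $G'$ has minimal degree in that hyperplane, so it lies on two
quadrics $q_1,q_2$ which are independent modulo $(q_0,l_0)$. The sections
$q_i(s)/l_0(s)$ enlarge $V$ to a system $V'\subset H^0(M,L)$ of dimension $n+4$. By
\eqref{eq:codim}, a positive-dimensional component $B_0$ of $B$ is a curve with
$\mu=1$ and $\psi(E)=\Pi$. Along such a curve, $q_i(s)$ has multiplicity exactly $2$
and $l_0(s)$ has multiplicity at least $2$. So $B_0$ is not in the base locus of $V'$,
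which is therefore finite. The image of $V'$ is a nondegenerate $n$-fold in
$\PP^{n+3}$, and has degree at least $4$. This contradicts \eqref{eq:degree}.

Thus $\deg G'\ge4$. The divisor of $c_0$ on $\Pi$ has degree $6$, so it contains $G'$
with multiplicity one. Hence $dq_0,dl_0,dc_0$ are independent at a general point of
$G'$. It follows that the relative differentials of the equations \eqref{eq:ci} are
independent at the image of a general point of $G$. The same holds for every other
prime divisor of $M$, because $dq_0\ne0$ and $l_0\ne0$ at its general point. It also
holds for $t\ne0$. At all these points $(s,y)$ is an immersion, since it pulls the
residue form of \eqref{eq:ci} back to $\pm\omega$.

By Lemma~\ref{lem:purity}, the two differentials are independent along the whole image
of $\widetilde\X$. The first of them vanishes where $t=0$ and $x=0$, so $B$ is empty.
Now \eqref{eq:degree} gives $3=2\deg\varphi$, which is absurd.
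\end{proof}

\section{Proofs of the deformation theorems}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
By Lemma~\ref{lem:cases} and Proposition~\ref{prop:B}, we are in case (A).
Proposition~\ref{prop:A} identifies $X_0$ with $Y_0$, which is a cubic hypersurface,
respectively a complete intersection of two quadrics.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Any two points of $S$ are joined by a chain of holomorphic disks, so we may assume
$S=\D$. Let $X_{t_0}$ be the given fiber, and define $L$ as in
Section~\ref{sec:prelim}. By Kodaira vanishing on $X_{t_0}$, the sheaves $\pi_*L^j$,
$j\ge1$, commute with base change at $t_0$. So a basis of $\pi_*L$ embeds $X_{t_0}$ in
$\PP^N$. The set of $t$ for which it fails to embed $X_t$ is closed analytic, by
properness, and is therefore discrete. For all other $t$, the fiber $X_t\subset\PP^N$
is a nondegenerate $n$-fold of degree $\delta$. If $\delta=3$, it is a cubic
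hypersurface. If $\delta=4$, the kernel of $\operatorname{Sym}^2\pi_*L\to\pi_*L^2$ has
rank two, so $X_t$ lies on two independent quadrics and equals their intersection.
Theorem~\ref{thm:limit} now applies at each point of the discrete set.
\end{proof}

\end{document}
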